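\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.35in]{geometry}

\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\z}{\mathbf z}
\newcommand{\s}{\mathbf s}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\w}{\mathbf w}
\newcommand{\rr}{\mathbf r}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Gal}{Gal}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Cubic equations in many variables]{Hilbert's tenth problem for cubic equations in many variables}
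\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm that decides whether a nondegenerate cubic equation in at least \(92\) variables has a solution in integers.
\end{abstract}

\maketitle
\thispagestyle{empty}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let \(\phi\in\ZZ[x_1,\ldots,x_n]\) be a polynomial of degree \(d\).
We call \(\phi\) \emph{soluble} if it has a zero in \(\ZZ^n\), and \emph{locally soluble} if it has a zero in \(\ZZ_p^n\) for every prime \(p\).
We call it \emph{nondegenerate} if its partial derivatives are linearly independent, which means that no linear substitution removes a variable.
Hilbert's tenth problem asks for an algorithm that decides solubility.

For \(d\leq2\), such an algorithm was found by Siegel \cite{siegel}, and a second one by Grunewald and Segal \cite{gs}.
For \(d\geq4\) there is none, by the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{mat}.
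The case \(d=3\) is open.

For \(d=3\), let \(C\) be the cubic part of \(\phi\), and let \(h(C)\) be the least codimension of a rational linear space on which \(C\) vanishes.
Davenport and Lewis \cite{dl} showed that local solubility implies solubility when \(h(C)\geq17\).
Bernert \cite{bernert} lowered this to \(h(C)\geq14\), by means of the averaged van der Corput differencing that Heath-Brown \cite{hb} introduced for cubic forms.
Browning and Heath-Brown \cite{bhb} obtained a result in terms of the singular locus of \(C\).
For recent work on the homogeneous problem in ten variables, see Bonolis, Browning, Glas and Wang \cite{bbgw}.

For small \(h(C)\), the closest earlier work is that of Watson.
In \cite{w67} he used a reduction to quadratic equations to treat nondegenerate equations with \(n\geq15\) and \(4\leq h(C)\leq n-3\).
He also observed that
\[
 (2x_1-1)(1+x_1^2+\cdots+x_n^2)+x_1x_2
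\]
is locally soluble but not soluble, however large \(n\) is.
Thus a test of congruences cannot serve as an algorithm, even in many variables.
Watson returned to the case \(h(C)\leq3\) in \cite{w69,w70}, where he introduced a supplementary congruence condition and studied reducible cubic parts.

In this paper, we solve Hilbert's tenth problem for all nondegenerate cubic equations in sufficiently many variables.
No assumption is made on \(h(C)\) or on singularities, and \(C\) itself may be degenerate.

\begin{theorem}\label{thm:main}
There is an algorithm that takes a nondegenerate cubic polynomial \(\phi\in\ZZ[x_1,\ldots,x_n]\) with \(n\geq92\) and decides whether \(\phi\) is soluble.
\end{theorem}

When \(C\) is irreducible, the answer is given by a single reciprocity condition.
We say that \(\phi\) is of \emph{norm type} if
\begin{equation}\label{eq:norm-type}
 \phi\equiv c\,N_{K/\QQ}(\Lambda)\pmod{\ell}
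\end{equation}
in \(\QQ[x_1,\ldots,x_n]\).
Here \(c\in\QQ^\times\), the field \(K\) is cyclic cubic, \(\ell\) and \(\Lambda\) are polynomials of degree one over \(\ZZ\) and \(K\) respectively, and the system \(\ell=\Lambda=0\) is required to have no rational solution.
For an abelian field \(K\) and a place \(v\) of \(\QQ\), let \(\theta_v:\QQ_v^\times\to\Gal(K/\QQ)\) be the local reciprocity map.

\begin{theorem}\label{thm:irreducible}
Let \(\phi\) be a nondegenerate, locally soluble cubic polynomial in \(n\geq92\) variables, and suppose that \(C\) is irreducible over \(\QQ\).
If \(\phi\) is not of norm type, then it is soluble.
If \(\phi\) is of norm type as in \eqref{eq:norm-type}, then it is soluble if and only if it has zeros \(\w_p\in\ZZ_p^n\) with \(\ell(\w_p)\neq0\) and
\[
 \prod_p\theta_p(\ell(\w_p))=1.
\]
\end{theorem}

This is the integral Brauer--Manin condition of Colliot-Th\'el\`ene and Xu \cite{ctx} for the cyclic algebra attached to \(K\) and \(\ell\).
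It fails for the locally soluble equation
\[
 (7x_1+2)(x_3^2+\cdots+x_n^2)=x_2^3+x_2^2-2x_2-1,
\]
because every prime factor of the right-hand side is \(7\) or is congruent to \(\pm1\) modulo \(7\).
Theorem~\ref{thm:irreducible} overlaps with Watson's papers on cubic equations, although our proof does not use their results.
The new assertion is Theorem~\ref{thm:main}, for which we know of no precedent.

Our method does not decide cubic equations in few variables.
It does show that the problem in degree three is confined to boundedly many variables, and that no higher degree admits an analogue of Theorem~\ref{thm:main}.

\begin{corollary}\label{cor:degrees}
Solubility is decidable for all cubic polynomials if and only if it is decidable for cubic polynomials in at most \(91\) variables.
For every \(d\geq4\) and every \(n_0\), it is undecidable for nondegenerate polynomials of degree \(d\) in at least \(n_0\) variables.
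\end{corollary}

\medskip
Like Watson, we view \(\phi\) as a family of quadratic polynomials when \(h(C)\) is small.
The proof then has three steps.
First, Lemma~\ref{lem:cases} shows that the fibres of small rank occupy at most one hyperplane of the base, apart from an easy case.
Second, Lemma~\ref{lem:admissible} decides whether that hyperplane causes an obstruction, using the familiar device of choosing its defining polynomial to be essentially prime.
Third, Proposition~\ref{prop:reducible} treats reducible \(C\), where the fibres may be ellipsoids that are too small for any local-to-global theorem.
In that case we either construct a zero or reduce to finitely many quadratic equations.

\subsection*{Notation}
We write \(\partial_\vv\) for the derivative in the direction \(\vv\).
The radical of a quadratic form is the kernel of its Hessian matrix.
Restricting a quadratic form to a subspace of codimension \(c\) lowers its rank by at most \(2c\), and we use this without comment.
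The word \emph{rank} refers to characteristic zero unless a prime is specified.

\section{Auxiliary results}

We collect the facts about quadratic equations, local zeros and sieving that are needed in the proof of Theorem~\ref{thm:main}.

\subsection{Quadratic equations}

The first lemma is classical.

\begin{lemma}\label{lem:quadratic}
Let \(f\in\ZZ[y_1,\ldots,y_m]\) be a locally soluble polynomial of degree at most two, with quadratic part \(Q\).
Then \(f\) is soluble in each of the following cases.
\begin{enumerate}
\item For some \(\vv\in\ZZ^m\), the derivative \(\partial_\vv f\) is a nonzero constant.
\item The form \(Q\) is indefinite of rank at least \(5\).
\item The form \(Q\) is positive semidefinite of rank at least \(5\), and \(f\) takes a value below \(-N(Q)\) on \(\RR^m\), where \(N(Q)\) is a suitable constant depending only on \(Q\).
\end{enumerate}
\end{lemma}

\begin{proof}
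In the first case, choose \(\y\) with \(\partial_\vv f\mid f(\y)\) and add a multiple of \(\vv\).
If we are not in the first case, then \(f\) is invariant under translation by the radical of \(Q\), so we may assume that \(Q\) is nonsingular.
The second case is now the local-to-global theorem for indefinite quadratic equations \cite{w61}.

In the third case, completing the square gives an equation \(Q(\delta\y+\mathbf b)=M\), where \(M\) is large and \(\delta\) depends only on \(Q\).
Only the class of \(\mathbf b\) modulo \(\delta\) matters.
A positive definite form in at least five variables represents, on a fixed residue class, all large integers that it represents there locally \cite{w60,chanoh}.
This completes the proof.
\end{proof}

By Hensel's lemma, a nonsingular zero in \(\ZZ_p^m\) persists under small changes to the coefficients.
We combine this with the next lemma.

\begin{lemma}\label{lem:local-quadratic}
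Let \(f\in\ZZ_p[y_1,\ldots,y_m]\) be quadratic, with quadratic part \(Q\).
\begin{enumerate}
\item If \(p\) is odd and \(Q\) has rank at least \(3\) modulo \(p\), then \(f\) has a zero in \(\ZZ_p^m\).
\item If \(\rank Q\geq5\) and \(f\) has a zero in \(\ZZ_p^m\), then it has a nonsingular one.
\item Let \(\mathcal K\) be a compact set of polynomials satisfying the hypotheses of \textup{(2)}.
Then \(f+e\) has a zero in \(\ZZ_p^m\) for all \(f\in\mathcal K\) and all sufficiently small \(e\in\ZZ_p\).
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), restrict to three variables in which \(Q\) is nonsingular modulo \(p\), and complete the square.
A nonsingular ternary form over \(\mathbb F_p\) takes every value at a nonzero vector, so Hensel's lemma applies.
For (2), if \(\y_0\) is a singular zero then \(f(\y_0+\uu)=Q(\uu)\).
A form of rank at least \(5\) over \(\QQ_p\) has a nonsingular zero \(\uu\), which we may scale to be integral.
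Part (3) follows from (2), Hensel's lemma and compactness.
\end{proof}

\begin{lemma}\label{lem:constant}
Let \(f\in\ZZ[\s,\y]\) be locally soluble.
Suppose that \(f-Q(\y)\) has degree at most one in \(\y=(y_1,\ldots,y_m)\), where \(Q\) is a quadratic form of rank at least \(5\) that does not depend on \(\s\).
Then \(f\) is soluble in each of the following cases.
\begin{enumerate}
\item The form \(Q\) is positive semidefinite, and \(f\) is unbounded below on \(\mathcal A\times\RR^m\) for every residue class \(\mathcal A\) of vectors \(\s\).
\item The total degree of \(f\) is three.
\end{enumerate}
\end{lemma}

\begin{proof}
For all but finitely many \(p\), Lemma~\ref{lem:local-quadratic}(1) gives a \(p\)-adic zero of \(f(\s,\cdot)\) for every \(\s\).
For each remaining \(p\), Lemma~\ref{lem:local-quadratic}(2) gives such a zero for all \(\s\) in a nonempty open set.
Hence there is a residue class \(\mathcal A\) on which \(f(\s,\cdot)\) is locally soluble.
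Case (1) now follows from Lemma~\ref{lem:quadratic}(3).

In case (2) we apply Lemma~\ref{lem:quadratic}(2) if \(Q\) is indefinite.
Otherwise we change the sign of \(f\) if necessary to make \(Q\) positive semidefinite.
The cubic part of \(f\) is negative at some integer vector, and \(f\to-\infty\) along every ray in that direction.
We are therefore in case (1).
\end{proof}

\subsection{Nonsingular local zeros}

Davenport and Lewis \cite{dl} prove a result of the following kind in fewer variables.
We include a short argument that is enough for us.

\begin{lemma}\label{lem:nonsingular}
Let \(\phi\) be a nondegenerate cubic polynomial over \(\ZZ\) in \(n\geq24\) variables, with a zero in \(\ZZ_p^n\).
Then it has a nonsingular zero in \(\ZZ_p^n\).
If \(\phi\) is irreducible over \(\QQ\), then its zeros in \(\ZZ_p^n\) are Zariski dense in the hypersurface \(\phi=0\).
\end{lemma}

\begin{proof}
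Suppose that every zero in \(\ZZ_p^n\) is singular.
Moving one of them to the origin, we have \(\phi=q+C\) for a quadratic form \(q\).
If \(\rank q\geq5\), then \(q\) has a nonsingular zero, and so does \(\eps^{-2}\phi(\eps\x)=q(\x)+\eps C(\x)\) for small \(\eps\neq0\).
This is impossible, so the radical \(R\subset\QQ_p^n\) of \(q\) has codimension at most \(4\).

Let \(\vv\in R\) satisfy \(C(\vv)=0\).
Then \(\eps\vv\) is a zero of \(\phi\) with gradient \(\eps^2\nabla C(\vv)\), whence \(\nabla C(\vv)=0\).
Writing \(g_\vv=\partial_\vv C=\partial_\vv\phi\), we obtain
\begin{equation}\label{eq:linear-direction}
 \phi(\w+\lambda\vv)=\phi(\w)+\lambda g_\vv(\w).
\end{equation}
The quadratic form \(g_\vv\) vanishes on \(R\), since otherwise \eqref{eq:linear-direction} would give a zero of \(C\) in \(R\) with nonzero gradient.
Thus \(C|_R\) is invariant under translation by each of its zeros.
These zeros therefore form a subspace \(R_0\), and \(C\) induces a cubic form on \(R/R_0\) with no nontrivial zero.
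By the theorem of Demyanov and Lewis \cite{lewis}, we have \(\dim R/R_0\leq9\), and so \(\dim R_0\geq11\).

By nondegeneracy, the forms \(g_\vv\) with \(\vv\in R_0\) span a space of dimension at least \(11\).
The quadratic forms whose radical contains \(R\) span a space of dimension at most \(10\).
Hence there are \(\vv\in R_0\), \(\rr\in R\) and \(\uu\in\QQ_p^n\) such that \(\rr\) and \(\uu\) are not orthogonal for \(g_\vv\).
At \(\w=\eps^2\rr+\eps^3\uu\) we have
\[
 \phi(\w)=O(\eps^6),\qquad g_\vv(\w)=c\eps^5+O(\eps^6),
\]
with \(c\neq0\).
For small \(\eps\), equation \eqref{eq:linear-direction} gives a nonsingular zero with \(\lambda=O(\eps)\).
This is a contradiction.

For the last assertion, note that \(\phi\) is absolutely irreducible, since a product of three linear factors is degenerate.
Any \(p\)-adic neighbourhood of a nonsingular point is therefore Zariski dense in the hypersurface.
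\end{proof}

\subsection{Sieving in codimension two}

\begin{lemma}\label{lem:sieve}
Let \(g_1,\ldots,g_r\in\ZZ[x_1,\ldots,x_h]\) have no common nonconstant factor, and let \(S\) be a sufficiently large finite set of primes.
For \(p\in S\), let \(\Omega_p\subset\ZZ_p^h\) be nonempty and open.
Let \(\mathcal C\subset\RR^h\) be a nonempty open cone.
Then there are \(\x_0\in\ZZ^h\) and \(\bxi\in\mathcal C\cap\ZZ^h\) with the following property.
For infinitely many positive integers \(\tau\), the point \(\x=\x_0+\tau\bxi\) lies in every \(\Omega_p\), and no prime outside \(S\) divides all the \(g_i(\x)\).
\end{lemma}

\begin{proof}
Let \(Z\) be the common zero locus of the \(g_i\).
Over \(\overline\QQ\) it is empty or has codimension at least two.
We require \(S\) to contain the finitely many primes for which \(Z(\mathbb F_p)=\mathbb F_p^h\).
Choose an integer \(N\) composed of primes in \(S\), and an integer point \(\x_0\notin Z(\QQ)\), such that \(\x_0+N\ZZ^h\subset\Omega_p\) for all \(p\in S\).
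Let \(S'\) be the finite set of primes \(p\notin S\) for which \(\x_0\) reduces into \(Z(\mathbb F_p)\).

The directions of lines through \(\x_0\) that meet \(Z\) lie in a proper subvariety.
Choose \(\bxi\in\mathcal C\cap N\ZZ^h\) outside this subvariety, in such a way that \(\x_0+\bxi\) does not reduce into \(Z(\mathbb F_p)\) for any \(p\in S'\).
The polynomials \(g_i(\x_0+\tau\bxi)\) in \(\tau\) have no common root, so only finitely many primes can divide all their values at an integer.
For those of these primes that lie outside \(S\), impose \(\tau\equiv1\pmod p\) if \(p\in S'\), and \(\tau\equiv0\pmod p\) otherwise.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Until the end of Proposition~\ref{prop:reducible}, let \(\phi\) be a nondegenerate cubic polynomial in \(n\geq92\) variables that is irreducible over \(\QQ\).
Suppose that we are given a rational subspace of codimension \(h\leq13\) on which \(C\) vanishes.
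We do not require \(h\) to be minimal.
After a unimodular substitution, the variables are \(\x=(x_1,\ldots,x_h)\) and \(\y=(y_1,\ldots,y_m)\), and
\begin{equation}\label{eq:fibration}
 \phi=Q_\x(\y)+\sum_{j=1}^mq_j(\x)y_j+c(\x),
 \qquad
 Q_\x=Q_0+\sum_{i=1}^hx_iQ_i.
\end{equation}
Here the \(Q_i\) are quadratic forms and \(\deg q_j\leq2\).
We call \(\phi(\x,\cdot)\) the \emph{fibre} over \(\x\).
Let \(R\subset\QQ^m\) be the intersection of the radicals of \(Q_0,\ldots,Q_h\).

\begin{lemma}\label{lem:cases}
At least one of the following holds, and such a case can be found effectively.
\begin{enumerate}
\item[(I)] We have \(\dim R\geq h+2\).
\item[(II)] The \(5\times5\) minors of the Hessian of \(Q_\x\) have no common nonconstant factor.
\item[(III)] After a unimodular change of \(\x\), there is \(\ell=ax_1+b\), with \(a,b\in\ZZ\) and \(a>0\), such that \(\rank Q_\x\leq4\) whenever \(\ell=0\).
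Moreover, \(\rank Q_1\geq13\), and \(\rank Q_i\leq4\) for \(i\geq2\).
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (I) and (II) fail.
Since \(n\geq6h+14\), we have
\begin{equation}\label{eq:codim}
 \codim R\geq n-2h-1\geq4h+13.
\end{equation}
Let \(Z\) be the set of \(\x\in\overline\QQ^h\) with \(\rank Q_\x\leq4\).
If \(Z\) contained \(h+1\) affinely independent points, then the corresponding forms would span all the \(Q_i\).
This would give \(\codim R\leq4h+4\), contrary to \eqref{eq:codim}.
Hence \(Z\) lies in a hyperplane.
It contains a hypersurface because (II) fails, so it equals that hyperplane.
Being stable under Galois conjugation, it is defined over \(\QQ\), and we may take its equation to be \(ax_1+b=0\).

Letting \(x_i\to\infty\) within \(Z\) shows that \(\rank Q_i\leq4\) for \(i\geq2\).
The form \(Q_0-(b/a)Q_1\) also has rank at most \(4\).
Thus \(\codim R\leq4h+\rank Q_1\), and \eqref{eq:codim} gives \(\rank Q_1\geq13\).
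\end{proof}

The first two cases give locally soluble fibres in abundance.

\begin{lemma}\label{lem:easy}
Suppose that \(\phi\) is locally soluble.
In case \textup{(I)}, it is soluble.
In case \textup{(II)}, let \(\mathcal C\subset\RR^h\) be a nonempty open cone.
Then there are \(\x_0\in\ZZ^h\) and \(\bxi\in\mathcal C\cap\ZZ^h\) such that, for infinitely many positive integers \(\tau\), the fibre over \(\x=\x_0+\tau\bxi\) is locally soluble and \(\rank Q_\x\geq5\).
\end{lemma}

\begin{proof}
The polynomial \(\partial\phi/\partial y_1\) is nonzero and has degree at most two.
By Lemma~\ref{lem:nonsingular}, it is nonzero at some zero of \(\phi\) in \(\ZZ_p^n\).
So for every \(p\) there is a nonempty open set \(\Omega_p\subset\ZZ_p^h\) over which the fibres have \(p\)-adic zeros.
In case (II) we apply Lemma~\ref{lem:sieve} to the minors, with \(2\in S\), and use Lemma~\ref{lem:local-quadratic}(1) outside \(S\).

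In case (I), let \(\vv\) run over a basis of \(R\cap\ZZ^m\).
The derivatives \(\partial_\vv\phi\) are at least \(h+2\) linearly independent polynomials in \(\x\), of degree at most two.
The multiples of a nonconstant polynomial that have degree at most two form a space of dimension at most \(h+1\).
So these derivatives have no common nonconstant factor.
Applied to them, Lemma~\ref{lem:sieve} produces a locally soluble fibre that satisfies Lemma~\ref{lem:quadratic}(1).
\end{proof}

Write \(\x'=(x_2,\ldots,x_h)\) and \(\phi_t=\phi(t,\x',\y)\).
We call an integer \(t\) \emph{admissible} if \(\phi_t\) is locally soluble.
In case (III), put
\[
 \psi=\phi_{-b/a}\in\QQ[\x',\y].
\]
We say that \(\psi\) is a \emph{norm} if \(\psi=cN_{K/\QQ}(\Lambda)\), where \(c\in\QQ^\times\), the field \(K\) has degree \(2\) or \(3\), and \(\Lambda\) is a polynomial of degree one over \(K\) with no rational zero.
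The norm is \emph{cyclic} if \(K/\QQ\) is Galois.

If \(\psi\) is neither a norm nor a nonzero constant, then it has a zero modulo every large prime.
This is clear if \(\psi\) has a rational zero, and it follows from the Lang--Weil estimate if \(\psi\) has an absolutely irreducible factor defined over \(\QQ\).
As \(\deg\psi\leq3\), any other nonconstant \(\psi\) is a constant times a product of conjugate linear factors, and is a norm.
Factoring \(\psi\) tells us which situation occurs.

\begin{lemma}\label{lem:large-primes}
In case \textup{(III)}, we can compute a finite set \(S\) of primes, containing those that divide \(2a\), such that the following hold for \(p\notin S\) and \(t\in\ZZ_p\).
\begin{enumerate}
\item If \(p\nmid\ell(t)\), then the fibre over \((t,\x')\) has a zero in \(\ZZ_p^m\) for every \(\x'\in\ZZ_p^{h-1}\).
\item If \(p\mid\ell(t)\) and \(\phi_t\) has a zero over \(\ZZ_p\), then \(\psi\) has a zero modulo \(p\).
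\item If \(v_p(\ell(t))=1\) and \(\psi\) has a zero modulo \(p\), then \(\phi_t\) has a zero over \(\ZZ_p\).
\item If \(\psi\) is a norm, then \(p\) is unramified in \(K\), and \(\psi\) has a zero modulo \(p\) exactly when \(p\) is not inert.
\end{enumerate}
\end{lemma}

\begin{proof}
Include in \(S\) the primes modulo which \(Q_1\) has rank less than \(13\).
We have
\begin{equation}\label{eq:split-form}
 Q_{(t,\x')}=a^{-1}\ell(t)Q_1+Q_{(-b/a,\x')},
\end{equation}
and the last form has rank at most \(4\).
So (1) follows from Lemma~\ref{lem:local-quadratic}(1).
Part (2) holds because \(\phi_t\equiv\psi\pmod p\).

For (3), lift a zero of \(\psi\) modulo \(p\) to \((\x',\y_0)\).
Let \(U\subset\ZZ_p^m\) be the radical of \(Q_{(-b/a,\x')}\), which is a direct summand of corank at most \(4\).
For \(\uu\in U\), equation \eqref{eq:split-form} gives
\[
 \phi(t,\x',\y_0+\uu)=\phi(t,\x',\y_0)+\lambda(\uu)+a^{-1}\ell(t)Q_1(\uu),
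\]
where \(\lambda\) is linear and the constant term is divisible by \(p\).
If \(\lambda\) is nonzero modulo \(p\), we apply Hensel's lemma.
Otherwise we divide by \(p\) and apply Lemma~\ref{lem:local-quadratic}(1), since \(Q_1|_U\) has rank at least \(5\) modulo \(p\).

For (4), write \(\Lambda=\sum\Lambda_i\omega_i\) in an integral basis of \(K\).
The \(\Lambda_i\) have no common rational zero, so \(\sum r_i\Lambda_i=1\) for some \(r_i\in\QQ\).
Enlarge \(S\) so that every \(p\notin S\) is unramified, the \(r_i\) and \(\Lambda_i\) are \(p\)-integral, and \(c\) and one coefficient of the linear part of \(\Lambda\) are units above \(p\).
If \(p\) is inert, a zero of \(\psi\) modulo \(p\) would be a common zero of the \(\Lambda_i\), which is impossible.
If \(p\) is not inert, there is a prime of degree one above it, and \(\Lambda\) has a zero modulo that prime.
\end{proof}

When \(\psi\) is a cyclic norm and \(\eps=\pm1\), we say that \(\eps\) is \emph{unobstructed} if there are zeros \(\w_p\in\ZZ_p^n\) of \(\phi\), for \(p\in S\), such that
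\begin{equation}\label{eq:reciprocity}
 \ell(\w_p)\neq0,
 \qquad
 \theta_\infty(\eps)\prod_{p\in S}\theta_p(\ell(\w_p))=1.
\end{equation}
This condition is decidable.
Indeed, \(\theta_p\) factors through the finite group \(\QQ_p^\times/\QQ_p^{\times6}\), on which it can be computed.
For a rational representative \(r\) of each class, the existence of a zero with \(\ell(\w_p)\in r\QQ_p^{\times6}\) is a first-order statement about \(\QQ_p\).
The theory of \(\QQ_p\) is decidable by the work of Ax and Kochen \cite{ak}, uniformly in \(p\).

\begin{lemma}\label{lem:admissible}
Suppose that case \textup{(III)} holds, and let \(\eps=\pm1\).
\begin{enumerate}
\item If \(\psi\) is a nonzero constant, then \(\ell(t)\mid a^3\psi\) for every admissible \(t\).
\item Suppose that \(\psi\) is a cyclic norm.
If some admissible \(t\) satisfies \(\eps\ell(t)>0\), then \(\eps\) is unobstructed.
If \(\eps\) is unobstructed, then there are infinitely many such \(t\).
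\item In all other cases, if \(\phi\) is locally soluble then infinitely many admissible \(t\) satisfy \(\eps\ell(t)>0\).
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the congruence \(a^3\phi\equiv a^3\psi\pmod\ell\) in \(\ZZ[\x,\y]\).
For the first assertion of (2), Lemma~\ref{lem:large-primes} shows that every prime outside \(S\) that divides \(\ell(t)\) splits in \(K\).
Thus \(\theta_p(\ell(t))=1\) for all \(p\notin S\), and the reciprocity law \(\prod_v\theta_v(\ell(t))=1\) gives \eqref{eq:reciprocity}.

We prove the two existence statements together.
For \(p\in S\), choose a zero \(\w_p\) with \(\ell(\w_p)\neq0\), using \eqref{eq:reciprocity} in (2) and Lemma~\ref{lem:nonsingular} in (3).
Let \(t_p\) be its first coordinate.
The quadratic part of the fibre through \(\w_p\) has rank at least \(9\), by \eqref{eq:split-form}.
Hence Lemma~\ref{lem:local-quadratic}(2) shows that \(\phi_t\) has a \(p\)-adic zero for all \(t\) near \(t_p\).
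Put
\[
 s=\eps\prod_{p\in S}p^{v_p(\ell(t_p))}.
\]
There is a reduced residue class such that, for every prime \(\pi\) in it, \(s\pi\) is as close as we please to \(\ell(t_p)\) for all \(p\in S\).
Then \(t=(s\pi-b)/a\) is an integer close to each \(t_p\).
By parts (1) and (3) of Lemma~\ref{lem:large-primes}, it is admissible as soon as \(\psi\) has a zero modulo \(\pi\).

If \(\psi\) is not a norm, this holds for all large \(\pi\).
If \(\psi\) is a cyclic norm, we compare \eqref{eq:reciprocity} with the reciprocity law for \(s\pi\).
This gives \(\theta_\pi(s\pi)=1\), so \(\pi\) splits in \(K\).
In both cases Dirichlet's theorem finishes the proof.

There remains the case of a cubic field \(K\) whose Galois closure has group \(S_3\).
The commutator subgroup \(A_3\) acts trivially on every abelian subfield of the closure.
The residue class of \(\pi\) therefore restricts its Frobenius element at most to a coset of \(A_3\).
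Each coset contains an element that is not a \(3\)-cycle, so Chebotarev's theorem supplies infinitely many \(\pi\) in the class that are not inert.
\end{proof}

We first deal with an irreducible cubic part.

\begin{proposition}\label{prop:irreducible}
Suppose that \(C\) is irreducible over \(\QQ\) and that \(\phi\) is locally soluble.
If case \textup{(III)} holds and \(\psi\) is a cyclic norm, then \(\phi\) is soluble if and only if \(\eps=1\) is unobstructed.
In all other cases, \(\phi\) is soluble.
\end{proposition}

\begin{proof}
Since \(x_1\nmid C\) in any coordinates, every \(\phi_t\) has degree three.
Case (I) is contained in Lemma~\ref{lem:easy}.

In case (II), suppose first that \(\sum_{i\geq1}\xi_iQ_i\) is indefinite for some real \(\bxi\).
Such \(\bxi\) form an open cone, so Lemma~\ref{lem:easy} gives a fibre to which Lemma~\ref{lem:quadratic}(2) applies.
Otherwise \(Q_1,\ldots,Q_h\) span a space of dimension at most one.
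Indeed, in a larger space there is a path from \(Q\) to \(-Q\) that avoids zero, and such a path cannot consist of semidefinite forms.
After a unimodular change of \(\x\), we then have \(Q_2=\cdots=Q_h=0\).
Lemma~\ref{lem:easy} gives an admissible \(t\) with \(\rank(Q_0+tQ_1)\geq5\), and \(\phi_t\) is soluble by Lemma~\ref{lem:constant}(2).

In case (III), we claim that \(\phi_t\) is soluble for every admissible \(t\) with \(\ell(t)\neq0\).
By \eqref{eq:split-form}, we have \(\rank Q_{(t,\x')}\geq9\) for all \(\x'\).
If \(Q_2=\cdots=Q_h=0\), the claim follows from Lemma~\ref{lem:constant}(2).
So assume that \(Q_2\neq0\), say.
By Lemmas~\ref{lem:large-primes}(1) and~\ref{lem:local-quadratic}(2), the fibre over \((t,\x')\) is locally soluble for all \(\x'\) in some residue class.
Fix \(\x'\) in this class.
Since \(\rank Q_2\leq4\), the form \(Q_{(t,\x')}\) is nonzero at some vector \(\vv\) in the radical of \(Q_2\).
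Choose \(\uu\) with \(Q_2(\uu)\neq0\), and vary \(x_2\) within its class.
The value \(Q_{(t,\x')}(\vv)\) stays fixed, while \(Q_{(t,\x')}(\uu)\) takes both signs.
Some locally soluble fibre is therefore indefinite, and Lemma~\ref{lem:quadratic}(2) proves the claim.

As \(\deg\psi=3\), the proposition now follows from Lemma~\ref{lem:admissible}.
Here we use that for a cyclic cubic norm the map \(\theta_\infty\) is trivial, and that \(\ell\) is then nonzero at every rational zero of \(\phi\).
\end{proof}

We next turn to a reducible cubic part, for which we may take \(h=1\).

\begin{proposition}\label{prop:reducible}
There is an algorithm that, given \(\phi\) as in \eqref{eq:fibration} with \(h=1\), either decides whether \(\phi\) is soluble, or correctly reports that the local solubility of \(\phi\) implies its solubility.
\end{proposition}

\begin{proof}
Write \(t=x_1\), so that \(\phi_t\) is the fibre over \(t\), with quadratic part \(Q^{(t)}=Q_0+tQ_1\).
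For each sign \(\eps\), we shall reach one of two outcomes.
\begin{enumerate}
\item[(A)] If \(\phi\) is locally soluble, then it is soluble.
\item[(B)] We have a finite list of equations of degree at most two.
A solution of any of them gives a zero of \(\phi\), and every zero with \(\eps t\geq0\) arises in this way.
\end{enumerate}
If (B) occurs for both signs, Siegel's algorithm \cite{siegel} decides solubility.
Any finite set of fibres can be added to the list, so in (B) we need only consider \(\eps t\) beyond a computable bound.

In case (I) we have (A).
In the other cases, Lemmas~\ref{lem:easy} and~\ref{lem:admissible} either bound \(\eps t\) for admissible \(t\), which gives (B), or show that local solubility implies the existence of admissible \(t\) with \(\eps t\) arbitrarily large.
We can tell which of these occurs, and we assume the latter.
Replacing \(t\) by \(-t\) if necessary, we take \(\eps=1\).

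\medskip
\noindent\emph{Reduction to definite fibres.}
The signature of \(Q^{(t)}\) is constant for large \(t\) and can be computed, and its rank is at least \(5\).
If the form is indefinite, Lemma~\ref{lem:quadratic}(2) gives (A).
Otherwise, after changing the sign of \(\phi\) if necessary, \(Q^{(t)}\) is positive semidefinite for \(t\geq t_1\), say, and so is \(Q_1\).
The identity \(Q^{(t)}=Q^{(t_1)}+(t-t_1)Q_1\) shows that its radical is \(R\) for \(t>t_1\).
If \(R\) contains an integer vector \(\vv\neq\boldsymbol0\), then \(\partial_\vv\phi\) is a nonzero polynomial in \(t\), and Lemma~\ref{lem:quadratic}(1) gives (A).
We may thus assume that \(Q^{(t)}\) is positive definite for large \(t\).

Split \(\QQ^m\) into the radical of \(Q_1\) and its orthogonal complement with respect to \(Q_0\).
This gives
\[
 Q^{(t)}=tA(\uu)+B(\uu)+D(\z),
 \qquad \uu\in\QQ^\mu,\quad \z\in\QQ^\nu,
\]
with \(A\) and \(D\) positive definite.
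If \(\nu\geq5\), we apply Lemma~\ref{lem:constant}(2) to \(\phi\), with the radical of \(Q_1\) as the quadratic block, and obtain (A).
So we assume that \(\nu\leq4\), and in particular \(\mu\geq33\).

\medskip
\noindent\emph{A normal form.}
There is \(\lambda\in\QQ\) such that \(B+\lambda A\) vanishes on a rational subspace of dimension \(9\).
To see this, let \(\lambda_1\leq\cdots\leq\lambda_\mu\) be the roots of \(\det(B+\lambda A)\), which are real.
If \(\lambda_9<\lambda_{\mu-8}\), take a rational \(\lambda\) between them that is not a root.
Then \(B+\lambda A\) has at least nine eigenvalues of each sign, and Meyer's theorem splits off nine hyperbolic planes.
Otherwise \(\lambda_9\) has multiplicity at least \(\mu-16>\mu/2\).
It is then rational, and the radical of \(B+\lambda_9A\) has dimension at least \(17\).

Replace \(t\) by a positive integer multiple of \(t-\lambda\) that is integral, and rename the forms.
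Now \(B\) vanishes on a subspace of dimension \(9\).
Translating \(\z\) by a quadratic polynomial in \(t\) removes the terms of \(\phi\) that are linear in \(\z\).
Translating \(\uu\) by a linear polynomial in \(t\) makes the terms that are linear in \(\uu\) independent of \(t\).
Finally, we rescale \(\uu\), \(\z\) and \(\phi\) to clear denominators.
The equation \(\phi=0\) becomes
\begin{equation}\label{eq:normal-form}
 tA(\uu)+G(\uu,\z)=tP(t),
 \qquad
 G=B(\uu)+L(\uu)+D(\z),
\end{equation}
where all coefficients are integers and \(\deg L\leq1\).
We have \(\deg P\leq2\) when \(\nu=0\).

These substitutions form a polynomial automorphism over \(\QQ\), and after the rescaling it has integer coefficients.
It therefore maps \(\ZZ^n\) onto a union \(\Gamma\) of residue classes modulo some computable \(N\).
An integer vector lies in \(\Gamma\) exactly when it lies in the image of \(\ZZ_p^n\) for each \(p\mid N\).
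For \(t\neq0\), equation \eqref{eq:normal-form} says that there is an integer \(k\) with
\begin{equation}\label{eq:system}
 A(\uu)+k=P(t),\qquad G(\uu,\z)=kt.
\end{equation}

\medskip
\noindent\emph{Small fibres.}
For large \(t\) we have \(G\geq-\frac12tA(\uu)-O(1)\), so every solution of \eqref{eq:normal-form} satisfies
\begin{equation}\label{eq:size}
 A(\uu)\leq2P(t)+O(1).
\end{equation}
All constants in this step are computable.
If \(P(t)\to-\infty\), there are no solutions with \(t\) large.
If \(P\) is constant, then \(\uu\) is bounded, and for each fixed \(\uu\) the equation \eqref{eq:normal-form} has degree at most two.

Suppose next that \(\nu=0\), and that \(\deg P=1\) or \(B=0\).
Then \eqref{eq:size} gives \(G(\uu)=O(t)\), so \(k\) is bounded.
For fixed \(k\), one equation in \eqref{eq:system} has degree at most one and the other has degree at most two.
Solving the former leaves a single equation of degree at most two.
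Restriction to a residue class in \(\Gamma\) does not raise degrees, so each of these situations gives (B).

\medskip
\noindent\emph{Construction of a zero.}
It remains to suppose that \(P(t)\to+\infty\), and that either \(\nu\geq1\), or \(\deg P=2\) and \(B\neq0\).
We shall prove (A).
Let \(G_2\) be the quadratic part of \(G\), and choose \(\bxi\in\ZZ^{\mu+\nu}\) with \(G_2(\bxi)\neq0\).
When \(\nu\geq1\), we take the \(\uu\)-component of \(\bxi\) to be zero.
Let \(U_0\subset\ZZ^\mu\) be a lattice of rank \(9\) on which \(B\) vanishes.

Assume that \(\phi\) is locally soluble.
Then there is an integer \(t_0>0\) such that, for every \(p\), equation \eqref{eq:normal-form} has a solution \((t_0,\w_p)\) in the image of \(\ZZ_p^n\).
Let \(T\) be the set of primes that divide \(2Nt_0\), or modulo which \(A|_{U_0}\) is singular.
For \(p\in T\), consider the polynomials
\[
 \vv\mapsto N^2A(\iota\vv)+\kappa(\vv),\qquad \vv\in\ZZ_p^7,
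\]
where \(\iota\) embeds \(\ZZ_p^7\) as a direct summand of \(U_0\otimes\ZZ_p\) and \(\kappa\) is a linear form over \(\ZZ_p\).
They form a compact set \(\mathcal K_p\), they vanish at the origin, and their quadratic parts have rank at least \(5\).

Choose an integer vector \(\w_0=(\uu_0,\z_0)\) close to \(\w_p\) for every \(p\in T\).
By adding a large and highly divisible multiple of \(\bxi\), we arrange that \(G(\w_0)G_2(\bxi)>0\).
If the approximation is close enough, then \((t_0,\w_0)\in\Gamma\), the number \(k_0=G(\w_0)/t_0\) is a nonzero integer, and
\[
 e=A(\uu_0)+k_0-P(t_0)
\]
is small enough for Lemma~\ref{lem:local-quadratic}(3) to apply to \(\mathcal K_p\), for every \(p\in T\).
Put
\[
 \w(s)=(\uu(s),\z(s))=\w_0+sNk_0\bxi,
 \qquad
 t(s)=G(\w(s))/k_0.
\]
Then \(t(s)\in\ZZ[s]\) is quadratic with positive leading coefficient, \(t(0)=t_0\), and \(t(s)\equiv t_0\pmod N\).

Choose a direct summand \(U\subset U_0\) of rank \(7\) whose elements \(\vv\) satisfy the two linear conditions \(\partial_\vv G(\w_0)=\partial_\vv\partial_{\bxi}G=0\).
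Since \(B\) vanishes on \(U\), we have \(G(\w(s)+N\vv)=G(\w(s))\) for \(\vv\in U\).
So the point \((t(s),\w(s)+N\vv)\) lies in \(\Gamma\) and satisfies the second equation of \eqref{eq:system} with \(k=k_0\).
The first equation reads
\[
 f(s,\vv)=A(\uu(s)+N\vv)+k_0-P(t(s))=0.
\]

The quadratic part of \(f\) in \(\vv\) is the fixed positive definite form \(N^2A|_U\).
For \(p\notin T\) it has rank at least \(5\) modulo \(p\), while for \(p\in T\) we have \(f(0,\cdot)-e\in\mathcal K_p\).
Hence \(f\) is locally soluble by Lemma~\ref{lem:local-quadratic}.
Moreover, \(f(s,\boldsymbol0)\to-\infty\) as \(s\to\infty\).
Indeed, if \(\nu\geq1\) then \(\uu(s)\) is constant, and if \(\nu=0\) then \(P(t(s))\) has degree four.
Lemma~\ref{lem:constant}(1) now gives an integer zero of \(f\), and hence of \(\phi\).
\end{proof}

We can now assemble the two theorems.
For large \(h(C)\), we use the theorem of Bernert \cite{bernert} in the following form: a nondegenerate cubic polynomial with \(h(C)\geq14\) is soluble if it has a nonsingular zero in \(\ZZ_p^n\) for every \(p\).
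By Lemma~\ref{lem:nonsingular}, local solubility suffices when \(n\geq24\).
\medskip

\begin{proof}[Proof of Theorem~\ref{thm:irreducible}]
Suppose that \(\phi\) is not of norm type.
If \(h(C)\geq14\), Bernert's theorem applies.
Otherwise Proposition~\ref{prop:irreducible} applies, since a cyclic norm \(\psi\) of degree three would give \eqref{eq:norm-type}.

Now suppose that \eqref{eq:norm-type} holds.
Take the rational subspace on which the linear parts of \(\ell\) and \(\Lambda\) vanish.
It has codimension \(h\leq4\), and \(C\) vanishes on it.
In \eqref{eq:fibration}, all terms that involve \(\y\) are divisible by \(\ell\).
Thus \(\dim R\leq h+1\) and (II) fails, so we are in case (III), with the given \(\ell\) up to sign and with \(\psi\) a cyclic norm from \(K\).
The sign is immaterial because \(K\) has odd degree.
For \(p\notin S\), Lemma~\ref{lem:large-primes} gives \(\theta_p(\ell(\w_p))=1\) at every zero with \(\ell(\w_p)\neq0\).
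The condition in the theorem therefore implies \eqref{eq:reciprocity}, and Proposition~\ref{prop:irreducible} shows that it is sufficient.
It is necessary by the reciprocity law, since \(\ell\) does not vanish at a rational zero of \(\phi\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If \(\phi\) is reducible over \(\QQ\), we apply Siegel's algorithm to its factors.
Otherwise we run the following three procedures in parallel, and stop at the first answer.
\begin{enumerate}
\item Search for a zero of \(\phi\) in \(\ZZ^n\).
\item Search for a modulus for which \(\phi\) has no zero.
\item If \(C\) is reducible, run the algorithm of Proposition~\ref{prop:reducible}, and return its decision if it makes one.
If \(C\) is irreducible, search for a rational subspace of codimension at most \(13\) on which \(C\) vanishes.
If one is found, case (III) holds, \(\psi\) is a cyclic norm, and \(\eps=1\) is not unobstructed, declare \(\phi\) insoluble.
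\end{enumerate}
Every answer is correct.
If \(\phi\) is soluble, the first procedure stops.
If \(\phi\) is not locally soluble, the second stops, by the compactness of \(\ZZ_p^n\).
If \(\phi\) is locally soluble but not soluble, then \(h(C)\leq13\) by Bernert's theorem.
In that case the third procedure gives an answer, by Propositions~\ref{prop:irreducible} and~\ref{prop:reducible}.
\end{proof}

It remains to compare the different degrees.
\medskip

\begin{proof}[Proof of Corollary~\ref{cor:degrees}]
If the partial derivatives of a polynomial span a space of dimension \(r\), then a computable unimodular substitution turns it into a nondegenerate polynomial in \(r\) variables.
Together with Theorem~\ref{thm:main}, this proves the first assertion.

By introducing new variables for products, any Diophantine equation can be replaced by a system \(f_1=\cdots=f_r=0\) of equations of degree at most two.
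For \(d\geq4\), this system is soluble exactly when the polynomial
\[
 (2t+1)^{d-4}\left(f_1^2+\cdots+f_r^2+y_1^4+\cdots+y_{n_0}^4\right)
\]
is soluble, where \(t,y_1,\ldots,y_{n_0}\) are further variables.
This polynomial has degree \(d\), and its derivatives with respect to the \(y_j\) are linearly independent.
It is therefore equivalent to a nondegenerate polynomial in at least \(n_0\) variables.
The second assertion follows from the negative solution of Hilbert's tenth problem \cite{mat}.
\end{proof}

\begin{thebibliography}{BBGW26}

\bibitem[AK65]{ak}
J.~Ax and S.~Kochen, \emph{Diophantine problems over local fields. II}, Amer. J. Math. \textbf{87} (1965), 631--648.

\bibitem[Ber23]{bernert}
C.~Bernert, \emph{Small solutions to homogeneous and inhomogeneous cubic equations}, arXiv:2310.02039.

\bibitem[BBGW26]{bbgw}
D.~Bonolis, T.~Browning, J.~Glas, and V.~Y. Wang, \emph{The Artin--Davenport conjecture on cubic forms}, arXiv:2610.08226.

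\bibitem[BHB09]{bhb}
T.~D. Browning and D.~R. Heath-Brown, \emph{Integral points on cubic hypersurfaces}, Analytic number theory: Essays in honour of Klaus Roth, Cambridge Univ. Press, 2009, pp.~75--90.

\bibitem[CO13]{chanoh}
W.~K. Chan and B.-K. Oh, \emph{Representations of integral quadratic polynomials}, Contemp. Math. \textbf{587} (2013), 31--46.

\bibitem[CTX09]{ctx}
J.-L. Colliot-Th\'el\`ene and F.~Xu, \emph{Brauer--Manin obstruction for integral points of homogeneous spaces and representation by integral quadratic forms}, Compos. Math. \textbf{145} (2009), 309--363.

\bibitem[DL64]{dl}
H.~Davenport and D.~J. Lewis, \emph{Non-homogeneous cubic equations}, J. London Math. Soc. \textbf{39} (1964), 657--671.

\bibitem[GS81]{gs}
F.~J. Grunewald and D.~Segal, \emph{How to solve a quadratic equation in integers}, Math. Proc. Cambridge Philos. Soc. \textbf{89} (1981), 1--5.

\bibitem[HB07]{hb}
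D.~R. Heath-Brown, \emph{Cubic forms in 14 variables}, Invent. Math. \textbf{170} (2007), 199--230.

\bibitem[Lew52]{lewis}
D.~J. Lewis, \emph{Cubic homogeneous polynomials over \(p\)-adic number fields}, Ann. of Math. (2) \textbf{56} (1952), 473--478.

\bibitem[Mat93]{mat}
Yu.~V. Matiyasevich, \emph{Hilbert's tenth problem}, MIT Press, 1993.

\bibitem[Sie72]{siegel}
C.~L. Siegel, \emph{Zur Theorie der quadratischen Formen}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1972), 21--46.

\bibitem[Wat60]{w60}
G.~L. Watson, \emph{Quadratic Diophantine equations}, Philos. Trans. Roy. Soc. London Ser. A \textbf{253} (1960), 227--254.

\bibitem[Wat61]{w61}
G.~L. Watson, \emph{Indefinite quadratic Diophantine equations}, Mathematika \textbf{8} (1961), 32--38.

\bibitem[Wat67]{w67}
G.~L. Watson, \emph{Non-homogeneous cubic equations}, Proc. London Math. Soc. (3) \textbf{17} (1967), 271--295.

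\bibitem[Wat69]{w69}
G.~L. Watson, \emph{Cubic Diophantine equations: a supplementary congruence condition}, Proc. London Math. Soc. (3) \textbf{19} (1969).

\bibitem[Wat70]{w70}
G.~L. Watson, \emph{Cubic Diophantine equations with reducible cubic part}, Proc. London Math. Soc. (3) \textbf{21} (1970).

\end{thebibliography}

\end{document}
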